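\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\EM}{\mathbf{H}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Grp}{\mathrm{Grp}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Cr}{cr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem*{Theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}

\title{Spaces of $h$-Cobordisms and the Stable Homology of Automorphism Groups of Free Nilpotent Groups}
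\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the space $\HH^s(B\Gamma)$ of stable $h$-cobordisms, integrally and for every group $\Gamma$, in terms of discrete groups. Waldhausen's $A(B\Gamma)$ turns out to be the inverse limit of the plus constructions on the stable automorphism groups of free nilpotent $\Gamma$-groups. The same argument shows that $A(B\Gamma)$ can be built from wedges of $2$-spheres, with no passage to higher dimensions, and that for finite $\Gamma$ the automorphisms of free pro-$p$ groups give topological cyclic homology.
\end{abstract}

\tableofcontents

\section*{Introduction}

Write $\HH^s(X)$ for the space of stable $h$-cobordisms of a space $X$. When $X=B\Gamma$, the $s$-cobordism theorem computes its set of components from two discrete groups, the general linear group $GL(\Z[\Gamma])$ and the group $\Gamma\wr\Sigma_\infty$ of monomial matrices. Rationally, the same two groups account for all the homotopy groups:
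\[
\pi_j\HH^s(B\Gamma)\otimes\Q\cong\pi_{j+1}\big(BGL(\Z[\Gamma])^+,\,B(\Gamma\wr\Sigma_\infty)^+\big)\otimes\Q .
\]
This is the starting point of Goodwillie, Igusa and Ohrt \cite{GIO}, who find rational generators for cyclic $\Gamma$ by an equivariant form of Hatcher's construction.

Integrally the formula fails already for $j=1$, because of the second obstruction of Hatcher and Wagoner \cite{HW,Ig}. Waldhausen \cite{W} repaired it by giving up discrete groups. Let $\G^k_n(\Gamma)$ be the monoid of pointed $\Gamma$-equivariant self-equivalences of $\Gamma_+\wedge\bigvee^nS^k$, and let $\G^k(\Gamma)$ be the limit over $n$. The correct replacement for $BGL(\Z[\Gamma])^+$ is
\[
A_0(B\Gamma)=\big(\colim_k B\G^k(\Gamma)\big)^+,
\]
the identity component of the algebraic $K$-theory of the space $B\Gamma$. Spheres of growing dimension are also needed in Hatcher's construction and in that of \cite{GIO}.

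Here we show that discrete groups suffice after all, and that the limit over $k$ can be dropped. Let $N_{c,n}$ be the free nilpotent group of class $c$ on the set $\Gamma\times\{1,\dots,n\}$. Let $\Aut_\Gamma(N_c)$ be the union over $n$ of its groups of $\Gamma$-equivariant automorphisms. For $c=1$ this is $GL(\Z[\Gamma])$. Given a prime $p$, let $\Pi_{c,n}$ be the largest quotient of $N_{c,n}$ of exponent dividing $p^c$, and define $\Aut_\Gamma(\Pi_c)$ in the same way. If $\Gamma$ is finite, the $\Pi_{c,n}$ are finite $p$-groups and their inverse limit over $c$ is a free pro-$p$ group. We prove:

\begin{Theorem*}[Main Theorem]
Let $\Gamma$ be any group.
\begin{enumerate}
\item There are $(\lfloor\log_2c\rfloor+2)$-connected maps $A_0(B\Gamma)\to B\Aut_\Gamma(N_c)^+$, compatible as $c$ varies. Thus
\[
A_0(B\Gamma)\simeq\holim_c B\Aut_\Gamma(N_c)^+ .
\]
Moreover, for $c\ge 2^j$,
\[
\pi_j\HH^s(B\Gamma)\cong\pi_{j+1}\big(B\Aut_\Gamma(N_c)^+,\,B(\Gamma\wr\Sigma_\infty)^+\big).
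\]
\item For every fixed $k\ge2$ the map $B\G^k(\Gamma)^+\to A_0(B\Gamma)$ is a homotopy equivalence.
\item If $\Gamma$ is finite, then
\[
\holim_c\big(B\Aut_\Gamma(\Pi_c)^+\big)^\wedge_p\simeq\Omega^\infty_0\,TC(\Sp[\Gamma])^\wedge_p ,
\]
and the map from $A_0(B\Gamma)$ induced by the quotients $N_{c,n}\to\Pi_{c,n}$ is the cyclotomic trace.
\end{enumerate}
\end{Theorem*}

The case $j=0$, $c=1$ of (1) is the usual description of the Whitehead group. Part (2) is false for $k=1$: Galatius \cite{Ga} proved that the automorphism groups of the free groups $F_n$ have the same stable homology as the symmetric groups. Combining his theorem with ours gives a fibration sequence
\[
\HH^s(*)\longrightarrow B\Aut(F_\infty)^+\longrightarrow\holim_cB\Aut(N_c)^+ .
\]
So the stable $h$-cobordisms of a disk measure exactly the effect of nilpotent completion on the stable homology of $\Aut(F_n)$. For trivial $\Gamma$, the space in (3) is the $p$-completion of $Q_0S^0\times\Omega_0^\infty\Sigma\mathbb{CP}^\infty_{-1}$ \cite{BHM}, so (3) is a pro-$p$ counterpart of Galatius's theorem. All three parts come from Theorem~\ref{suspension}, which identifies the stable homology of the automorphism groups in any nilpotent variety of groups.

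The closest earlier work is due to Szymik. For trivial $\Gamma$ he proved homological stability for $\Aut(N_{c,n})$ \cite{Sz1} and showed that the stable rational homology is that of $GL(\Z)$ \cite{Sz2}. The resulting tower of $K$-theory spectra is studied by Bohmann and Szymik \cite{BS}. We know of no earlier identification of the integral homology, or of the limit of the tower. Our proof combines a construction of Dold and Puppe \cite{DP} with a vanishing theorem for the homology of $GL$ that goes back to Betley \cite{Be} and Scorichenko \cite{FP}. The ring spectra that appear are those of Schwede \cite{Sch}.

\subsection*{Outline of the paper}

The first section recalls how $\HH^s(B\Gamma)$ is related to algebraic $K$-theory.

The second section collects the facts that we need about polynomial functors and the lower central series.

In the third section we attach to each nilpotent variety a sequence of simplicial groups $\Aut^k$, connected by suspension maps. The first of them is a discrete automorphism group, and their limit is the general linear group of a ring spectrum.

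In the fourth section we prove that each suspension map is a homology isomorphism, and we deduce the Main Theorem. The point is that the fiber of a suspension map is built from functors with more covariant than contravariant variables. Such functors contribute nothing to stable homology.

\section{Review of spaces of $h$-cobordisms}

\subsection{Plus constructions}\label{plus}

Let $G_n$ be grouplike simplicial monoids such that $\coprod_nBG_n$ is an $E_\infty$-space under a block sum, and let $G=\colim_nG_n$. By the group completion theorem \cite{MS,RW}, there is an acyclic map from $BG$ to the identity component of the group completion. That component is $BG^+$. It is an infinite loopspace, so a map $BG\to BG'$ that is an isomorphism on integral homology induces an equivalence $BG^+\simeq BG'^+$. If $BG\to BG'$ is $m$-connected with $m\ge2$, then so is $BG^+\to BG'^+$, which is obtained from it by pushout.

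\subsection{Relation with algebraic $K$-theory}

For the definition of $\HH^s(X)$ see \cite[\S1]{GIO}. If $S$ is a connective ring spectrum, then $BGL(S)^+$ is the identity component of its $K$-theory space. For the spherical group ring we have $BGL(\Sp[\Gamma])\simeq\colim_kB\G^k(\Gamma)$, and its plus construction is $A_0(B\Gamma)$ \cite[Theorem 2.2.1]{W}.

The Barratt--Priddy--Quillen--Segal theorem identifies $B(\Gamma\wr\Sigma_\infty)^+$ with the identity component of $Q(B\Gamma_+)$. The stable parametrized $h$-cobordism theorem therefore takes the following form.

\begin{Theorem}[\cite{WJR}]\label{wjr}
The space $\HH^s(B\Gamma)$ is the homotopy fiber of the map $B(\Gamma\wr\Sigma_\infty)^+\to A_0(B\Gamma)$ given by monomial matrices.
\end{Theorem}

For part (3) of the Main Theorem we also need a fact about the cyclotomic trace.

\begin{Theorem}\label{trace}
Let $S$ be a connective ring spectrum such that $\pi_0S$ is a finite ring of $p$-power order. Then the trace induces an equivalence $(BGL(S)^+)^\wedge_p\simeq\Omega^\infty_0TC(S)^\wedge_p$.
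\end{Theorem}

Indeed, the fiber of the trace is the same for $S$ as for $\pi_0S$ \cite[Theorem 7.0.0.2]{DGM}, and the case of $\pi_0S$ is contained in \cite[Theorem C]{HM}.

\section{Review of polynomial functors and nilpotent groups}

\subsection{Cross effects and suspension}

Let $\Phi$ be a functor from free modules over some ring to abelian groups. It is \emph{reduced} if $\Phi(0)=0$. In that case its $q$-th cross effect $\Cr_q\Phi(P_1,\dots,P_q)$ is the quotient of $\Phi(P_1\oplus\dots\oplus P_q)$ by the images of the $q$ partial sums that omit one $P_i$. It is a natural direct summand, it is reduced in each variable, and it is an exact functor of $\Phi$. We say that $\Phi$ is \emph{polynomial} of degree at most $r$ if $\Cr_{r+1}\Phi=0$. Then $\Cr_r\Phi$ is additive in each variable.

Let $S^1=\Delta^1/\partial\Delta^1$ and let $S^k$ be its $k$-fold smash power. For a module $P$ put $P[k]=\widetilde\Z[S^k]\otimes P$. Functors are applied to simplicial objects degreewise. A spectrum or simplicial abelian group is \emph{$m$-connective} if it has no homotopy below degree $m$.

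\begin{Lemma}[Dold--Puppe \cite{DP}]\label{dp}
Let $\Phi$ be reduced and polynomial.
\begin{enumerate}
\item[(a)] $\Cr_q\Phi(P_1[k],\dots,P_q[k])$ is $qk$-connective.
\item[(b)] The mapping cone of the natural map $\widetilde\Z[S^1]\otimes\Phi(P[k])\to\Phi(P[k+1])$ has a natural finite filtration with quotients $\Sigma^q\Cr_q\Phi(P[k],\dots,P[k])$, for $q\ge2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Functors applied degreewise preserve simplicial homotopies. So in (a) we may replace $P_i[k]$ by the Eilenberg--MacLane module $K(P_i,k)$, which vanishes below degree $k$. The claim then follows from the Eilenberg--Zilber theorem.

In (b) the target is the diagonal of the bisimplicial abelian group $[q]\mapsto\Phi(P[k]^{\oplus q})$. Its normalized complex in the $q$-direction has $\Cr_q\Phi(P[k],\dots,P[k])$ in degree $q$. The source maps isomorphically onto the part with $q=1$.
\end{proof}

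\subsection{Varieties of groups}\label{varieties}

A \emph{variety} $\V$ is the class of all groups satisfying some set of laws. We exclude the trivial variety. Examples are the variety $\Grp$ of all groups and the variety $\Nil_c$ of groups of nilpotency class at most $c$. We call $\V$ nilpotent if it is contained in some $\Nil_c$. For a pointed set $X$, let $V(X)$ be the free group in $\V$ on $X$, with the basepoint set equal to $1$. Its abelianization is a free $\Z/e$-module, where $e\ge0$ depends only on $\V$.

Put $\V_j=\V\cap\Nil_j$. Its free groups are $V_j=V/\gamma_{j+1}V$, where $\gamma_*$ is the lower central series. Let $L_j=\gamma_jV/\gamma_{j+1}V$. The iterated commutator is a natural surjection $(V^{ab})^{\otimes j}\to L_j$. Hence the effect of a homomorphism on $L_j$ depends only on its effect on abelianizations. Every linear map between the abelianizations lifts to a homomorphism. Thus $L_j$ is a reduced functor on free $\Z/e$-modules, polynomial of degree at most $j$.

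\begin{Lemma}\label{conn}
If $j\ge2$ and $k\ge1$, then $L_j(P[k])$ is $(k+1)$-connective.
\end{Lemma}

\begin{proof}
Use $K(P,k)$ in place of $P[k]$. The surjection $K(P,k)^{\otimes j}\to L_j(K(P,k))$ is onto on $\pi_k$, since both sides vanish below degree $k$. Its source is $jk$-connective.
\end{proof}

We will use two convergence theorems.

\begin{Theorem}\label{curtis}
Let $F$ be an $m$-connected free simplicial group, with $m\ge0$.
\begin{enumerate}
\item[(a)] \textup{(Curtis \cite{Cu})} The subgroup $\gamma_rF$ is $(m+\lceil\log_2r\rceil)$-connected.
\item[(b)] \textup{(Quillen \cite{Q1})} If $F$ is finitely generated in each degree, then its degreewise pro-$p$ completion has homotopy groups $\pi_*F\otimes\Z_p$.
\end{enumerate}
\end{Theorem}

\section{Construction of the comparison maps}

Fix a group $\Gamma$ and a variety $\V$. Put $R=(\Z/e)[\Gamma]$ and $GL=\bigcup_nGL_n(R)$. The group $\Gamma$ acts on the right, and $R^n$ is a right module.

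\subsection{The groups $\Aut^k(\V)$}

Let
\[
V^k_n=V\big(S^k\wedge(\Gamma\times\{1,\dots,n\})_+\big).
\]
This is a simplicial group with an action of $\Gamma$, and its abelianization is $R^n[k]$. Let $\End^k_n(\V)$ be its simplicial monoid of equivariant endomorphisms. A $q$-simplex is a family of equivariant endomorphisms of the groups $(V^k_n)_r$, one for each $r$-simplex of $\Delta^q$, compatible with faces and degeneracies. Restriction to generators identifies the underlying simplicial set with $(\Omega^kV^k_n)^n$.

Let $\hAut^k_n(\V)$ be the union of the invertible components of $\End_n^k(\V)$. If $\V$ is nilpotent, let $\Aut^k_n(\V)\subset\End_n^k(\V)$ consist of the simplices whose abelianization is given by a constant matrix in $GL_n(R)$. We drop the subscript $n$ to denote the limit under extension by the identity. Note that $\Aut^0(\V)$ is discrete, that $\Aut^0(\Nil_c)=\Aut_\Gamma(N_c)$, and that $\Aut^k(\V_1)=GL$. Coproducts in $\V$ provide block sums, so \S\ref{plus} applies to all of these monoids.

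\begin{Lemma}\label{extension}
Let $\V$ be nilpotent.
\begin{enumerate}
\item[(a)] $\Aut^k(\V)$ is a simplicial group. For $j\ge2$ there is a degreewise exact sequence
\[
1\to A^k_j\to\Aut^k(\V_j)\to\Aut^k(\V_{j-1})\to1,
\]
where
\[
A^k_j=\colim_n\Hom_R\big(R^n,\Omega^kL_j(R^n[k])\big).
\]
Conjugation acts on $A^k_j$ through the evident action of $GL$.
\item[(b)] If $k\ge1$, then $\pi_0\End^k_n(\V)=M_n(R)$, and $\Aut^k(\V)\to\hAut^k(\V)$ is a weak equivalence.
\end{enumerate}
\end{Lemma}

\begin{proof}
An endomorphism of a free $\V$-group that is bijective on the abelianization is bijective on each $L_j$, and so it is an automorphism. Hence $\Aut^k(\V)$ is a simplicial group.

The map $(V_j)^k_n\to(V_{j-1})^k_n$ is a surjection whose kernel $L_j(R^n[k])$ is $k$-connective. After applying $\Omega^k$ it is therefore a fibration that is onto on $\pi_0$, and so it is surjective. This shows that every simplex of $\End^k_n(\V_{j-1})$ lifts.

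The lifts of the identity are the maps $x\mapsto x\phi(x)$, where $\phi$ is an equivariant homomorphism to the central subgroup $L_j$. Such a $\phi$ factors through the abelianization, so it vanishes on $L_j$, and composition of lifts corresponds to addition of the $\phi$'s. Conjugation by an automorphism with abelianization $g$ takes $\phi$ to $L_j(g)\,\phi\,g^{-1}$. This proves (a).

The map $\End^k_n(\V)\to\End^k_n(\V_1)$ is a fibration, and the constant matrices $M_n(R)$ are weakly equivalent to its target. For $k\ge1$ its fibers are connected, by Lemma~\ref{conn}. This proves (b).
\end{proof}

\subsection{Suspension}

In degree $r$ the group $V^{k+1}_n$ is a coproduct of copies of $(V^k_n)_r$, one for each $r$-simplex of $S^1$ other than the basepoint. Letting an endomorphism act on every copy defines a homomorphism
\[
\sigma:\End^k_n(\V)\to\End^{k+1}_n(\V).
\]
It does not change the matrix, and it commutes with increasing $n$ and with passing to a subvariety. For nilpotent $\V$ it therefore gives a map between the exact sequences of Lemma~\ref{extension} for $k$ and for $k+1$.

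\begin{Lemma}\label{fiber}
The map $\sigma:A^k_j\to A^{k+1}_j$ is $k$-connected. In particular it is onto on $\pi_0$. Its homotopy fiber has, up to $GL$-equivariant weak equivalence, a finite filtration with quotients
\[
\Sigma^{q-2}\colim_n\Hom_R\big(R^n,\Omega^k\Cr_qL_j(R^n[k],\dots,R^n[k])\big),\qquad q\ge2.
\]
\end{Lemma}

\begin{proof}
The suspension of $x\mapsto x\phi(x)$ multiplies a generator $x$ in the $t$-th copy by the image of $\phi(x)$ under the inclusion of that copy. So $\sigma$ is induced by the map of Lemma~\ref{dp}(b) for $\Phi=L_j$, looped $k+1$ times. By Lemma~\ref{dp}(a) this looping merely shifts the chain complexes involved. We obtain the stated filtration on the desuspended mapping cone. Its $q$-th quotient is $((q-1)k+q-2)$-connective, hence $k$-connective.
\end{proof}

\subsection{The ring spectrum $\Sp_\V[\Gamma]$}

Simplicial $\V$-groups with $\Gamma$-action form a pointed simplicial model category. In it $V^k_n$ is cofibrant and fibrant, and is the $k$-fold suspension of the $n$-fold coproduct of $V^0_1$. Inverting suspension gives a stable homotopy theory. Let $\Sp_\V[\Gamma]$ be the endomorphism ring spectrum of $V^0_1$ there. For trivial $\Gamma$ this is the ring spectrum that Schwede \cite{Sch} attaches to $\V$.

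The underlying spectrum of $\Sp_\V[\Gamma]$ is $k\mapsto V^k_1$. In the stable theory coproducts are direct sums, so $\colim_k\End^k_n(\V)$ is the space of $n\times n$ matrices over $\Sp_\V[\Gamma]$. Thus
\begin{equation}\label{limit}
\colim_kB\hAut^k(\V)\simeq BGL(\Sp_\V[\Gamma]),
\end{equation}
naturally with respect to passing to subvarieties. If $\V$ is nilpotent then $\pi_0\Sp_\V[\Gamma]=R$. Moreover, Lemma~\ref{fiber} (with $n=1$, where the same proof applies) and induction on the class give
\begin{equation}\label{stable}
\pi_i\Sp_\V[\Gamma]=\pi_{i+k}V^k_1\qquad(k>i).
\end{equation}

If $\V=\Grp$, then $V^k_n$ is Milnor's model for the loop group of $\Gamma_+\wedge\bigvee^nS^{k+1}$. Kan's equivalence between simplicial groups and pointed connected spaces preserves coproducts and suspensions. Hence
\begin{equation}\label{kan}
B\hAut^k(\Grp)\simeq B\G^{k+1}(\Gamma),\qquad \Sp_\Grp[\Gamma]\simeq\Sp[\Gamma],
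\end{equation}
and $\sigma$ corresponds to the ordinary suspension.

Finally, $\Gamma\wr\Sigma_n$ permutes the generators of $V^k_n$. This gives homomorphisms from $\Gamma\wr\Sigma_\infty$ to all of the monoids above, and they commute with all of the maps above.

\section{Proof of the Main Theorem}

The essential step is the following statement.

\begin{Theorem}\label{suspension}
For every group $\Gamma$, every nilpotent variety $\V$ and every $k\ge0$, the map
\[
\sigma:B\Aut^k(\V)\to B\Aut^{k+1}(\V)
\]
is an isomorphism on integral homology. Consequently
\[
B\Aut^0(\V)^+\simeq BGL(\Sp_\V[\Gamma])^+ .
\]
\end{Theorem}

The second sentence follows from the first by Lemma~\ref{extension}(b), equation \eqref{limit} and \S\ref{plus}.

\subsection{Reduction to Theorem \ref{suspension}}

\begin{proof}[Proof of parts (1) and (2) assuming Theorem \ref{suspension}]
Put $\ell=\lceil\log_2(c+1)\rceil=\lfloor\log_2c\rfloor+1$. Let $k\ge1$, and let $F$ be the group $V^k_n$ for the variety $\Grp$. It is free and $(k-1)$-connected. By Theorem~\ref{curtis}(a), $(\Omega^k\gamma_{c+1}F)^n$ is $(\ell-1)$-connected. Hence $\End^k_n(\Grp)\to\End^k_n(\Nil_c)$ is $\ell$-connected, and
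\begin{equation}\label{approx}
B\hAut^k(\Grp)\to B\hAut^k(\Nil_c)\quad\text{is $(\ell+1)$-connected.}
\end{equation}

These maps commute with $\sigma$, and $\sigma$ is a homology isomorphism on their targets. Since $c$ is arbitrary, $\sigma$ is a homology isomorphism on their sources for every $k\ge1$. By \eqref{kan}, this is part (2).

Now pass to the limit over $k$ in \eqref{approx} and apply the plus construction. We get maps of towers
\[
A_0(B\Gamma)\longrightarrow BGL(\Sp_{\Nil_c}[\Gamma])^+\overset{\simeq}{\longleftarrow}B\Aut_\Gamma(N_c)^+
\]
under $B(\Gamma\wr\Sigma_\infty)^+$, of which the first is $(\ell+1)$-connected. By Theorem~\ref{wjr} the induced map from $\HH^s(B\Gamma)$ to the homotopy fiber of
\[
B(\Gamma\wr\Sigma_\infty)^+\to B\Aut_\Gamma(N_c)^+
\]
is $\ell$-connected. It is therefore bijective on $\pi_j$ for $j<\ell$, that is, for $c\ge2^j$. This is part (1).
\end{proof}

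\begin{proof}[Proof of part (3) assuming Theorem \ref{suspension}]
Let $\V$ be the variety of groups of class at most $c$ and exponent dividing $p^c$, and write $S_c=\Sp_\V[\Gamma]$. Since $\Gamma$ is finite, $\pi_0S_c=(\Z/p^c)[\Gamma]$ is finite. Theorems \ref{suspension} and \ref{trace} give
\[
\big(B\Aut_\Gamma(\Pi_c)^+\big)^\wedge_p\simeq\Omega^\infty_0TC(S_c)^\wedge_p .
\]
These spaces have finite fundamental groups, so their homotopy limit is connected. It remains to prove that $TC(\Sp[\Gamma])^\wedge_p\simeq\holim_cTC(S_c)^\wedge_p$. The assertion about the trace then follows from its naturality.

By \eqref{stable} the groups $\pi_iS_c$ are finite. By \eqref{stable} and Theorem~\ref{curtis}(b), their inverse limit is $\pi_i\Sp[\Gamma]\otimes\Z_p$. So the mapping cones $C_c$ of $\Sp[\Gamma]/p\to S_c/p$ have finite homotopy groups and contractible homotopy limit. It follows that each tower $\{\pi_iC_c\}$ is pro-zero, and hence that each tower of Postnikov sections $\{\tau_{\le m}C_c\}$ is pro-zero. This property is preserved by smashing with any tower of connective spectra.

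Replacing one smash factor at a time, we see that the cones of
\[
\Sp[\Gamma]^{\wedge q}/p\to S_c^{\wedge q}/p
\]
have pro-zero homotopy groups for every $q$. By the skeletal filtration the same holds for $THH/p$. Thus $THH(\Sp[\Gamma])^\wedge_p\simeq\holim_cTHH(S_c)^\wedge_p$. For connective ring spectra, $p$-complete $TC$ is the fiber of a natural map between the $p$-completions of $THH^{hS^1}$ and $THH^{tS^1}$ \cite[Corollary 1.5]{NS}. Both constructions commute with limits of towers of connective spectra, and the claim follows.
\end{proof}

\begin{Remark}
For $\V=\Nil_c$ the functor $L_j$ is the $j$-th free Lie power. Multiplication by $j$ on $L_j$ factors through the $j$-th tensor power, and for $j\ge2$ the latter has no stable homotopy. So $\pi_i\Sp_{\Nil_c}[\Gamma]$ is killed by $c!$ for $i>0$. By Theorem~\ref{suspension}, $\Aut_\Gamma(N_c)\to GL(\Z[\Gamma])$ is then an isomorphism on homology with coefficients in $\Z[1/c!]$. This contains the rational theorem of \cite{Sz2}.
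\end{Remark}

\subsection{Calculation of the effect of suspension}

Let $\mathcal P$ be the category of finitely generated free $R$-modules. Consider a functor
\[
\T:(\mathcal P^{op})^a\times\mathcal P^b\to\text{(abelian groups)}
\]
that is additive in each of its first $a$ variables, and reduced and polynomial in each of the last $b$. The projections $R^{n+1}\to R^n$ and the inclusions $R^n\to R^{n+1}$ define a $GL$-module
\[
T=\colim_n\T(R^n,\dots,R^n).
\]
We call $T$ a \emph{coefficient system of type $(a,b)$}. It is \emph{nonnegative} if $b\ge a$ and \emph{positive} if $b>a$. The trivial module $\Z$ has type $(0,0)$.

We will deduce Theorem~\ref{suspension} from the next lemma, whose proof is given in \S\ref{vanishingproof}.

\begin{Lemma}\label{vanishing}
If $T$ is a positive coefficient system, then $H_*(GL;T)=0$.
\end{Lemma}

Write $\EM T$ for the Eilenberg--MacLane spectrum of a module or simplicial module $T$. Let $\N$ be the smallest class of connective spectra with $GL$-action such that:
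\begin{enumerate}
\item[(i)] it contains $\EM T$ for every nonnegative coefficient system $T$;
\item[(ii)] it is closed under weak equivalences, homotopy colimits and extensions;
\item[(iii)] it contains $E$ whenever, for every $m$, it contains some $E'$ with $\tau_{\le m}E\simeq\tau_{\le m}E'$.
\end{enumerate}
Define $\N^+\subset\N$ in the same way, using positive coefficient systems in (i). A connective spectrum whose homotopy groups are nonnegative (positive) coefficient systems belongs to $\N$ (to $\N^+$), by its Postnikov tower.

\begin{Lemma}\label{closure}
\begin{enumerate}
\item[(a)] The class $\N$ is closed under smash products, and $\N\wedge\N^+\subset\N^+$.
\item[(b)] Let $K$ be a simplicial $GL$-module. If $\EM K$ is in $\N$ or in $\N^+$, then so is $\Sigma^{-1}\Sigma^\infty BK$.
\item[(c)] For $j\geq2$, the spectrum $\EM A^k_j$ is in $\N$, and the homotopy fiber of $\sigma:\EM A^k_j\to\EM A^{k+1}_j$ is in $\N^+$.
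\end{enumerate}
\end{Lemma}

\begin{proof}
Smashing with a connective spectrum respects the operations (ii) and (iii), so it is enough to check (a) on generators. The functor $\pi_i(\EM(-)\wedge\EM(-))$ is additive in each argument and commutes with direct limits. If $T$ and $T'$ have types $(a,b)$ and $(a',b')$, then $\pi_i(\EM T\wedge\EM T')$ therefore has type $(a+a',b+b')$.

For (b), we have $BK\simeq\Omega^\infty\Sigma\EM K$. On $0$-connected spectra $E$, the Taylor tower of $\Sigma^\infty\Omega^\infty E$ converges, with connectivity tending to infinity, and its layers are $(E^{\wedge r})_{h\Sigma_r}$ for $r\ge1$ \cite{AK}. For $E=\Sigma\EM K$, the desuspended $r$-th layer is a homotopy colimit over $B\Sigma_r$ of copies of $\Sigma^{r-1}(\EM K)^{\wedge r}$. Now use (a), (ii) and (iii).

For (c), consider the functor
\[
(P,P_1,\dots,P_q)\mapsto\Hom_R\big(P,\pi_{i+k}\Cr_qL_j(P_1[k],\dots,P_q[k])\big).
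\]
It is additive in $P$, and reduced and polynomial in each $P_t$, so it defines a coefficient system of type $(1,q)$. For $q=1$ this is $\pi_iA^k_j$. For $q\ge2$ these systems are positive, and they are the homotopy groups of the quotients in Lemma~\ref{fiber}.
\end{proof}

Call a simplicial group $U$ with a homomorphism to $GL$ \emph{good} if $H_*(BU;T)=0$ for every positive coefficient system $T$. Lemma~\ref{vanishing} says that $GL$ is good.

\begin{Lemma}\label{descent}
Let $1\to K\to U\to Q\to1$ be an extension of simplicial groups, with $Q$ mapping to $GL$. Assume that $K$ is a simplicial $GL$-module on which conjugation acts through $GL$.
\begin{enumerate}
\item[(a)] If $\EM K\in\N$ and $Q$ is good, then $U$ is good.
\item[(b)] If $\EM K\in\N^+$ and $U$ is good, then $BU\to BQ$ is an isomorphism on integral homology.
\end{enumerate}
\end{Lemma}

\begin{proof}
We begin with an observation. Suppose that $H_i(BU;T)=0$ for all positive $T$ and all $i<m$. Then the homotopy orbit spectrum $E_{hU}$ is $m$-connective for every $E\in\N^+$, because this property is preserved by (ii) and (iii).

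Let $U^{(s)}$ be the $(s+1)$-fold fiber product of $U$ over $Q$. Since $U\to Q$ is surjective, the realization of $[s]\mapsto BU^{(s)}$ is weakly equivalent to $BQ$. The coordinates $u_0$ and $u_iu_{i-1}^{-1}$ identify $U^{(s)}$ with $K^s\rtimes U$. In these coordinates the degeneracies insert the identity element of $K$.

Put $E=\Sigma^{-1}\Sigma^\infty BK$. For any $GL$-module $T$, the skeletal filtration gives a filtration of the mapping cone of $(\EM T)_{hU}\to(\EM T)_{hQ}$, with quotients
\begin{equation}\label{cech}
\Sigma^s\big(\EM T\wedge(\Sigma^\infty BK)^{\wedge s}\big)_{hU}=\Sigma^{2s}\big(\EM T\wedge E^{\wedge s}\big)_{hU},\qquad s\ge1.
\end{equation}

For (a), we prove by induction on $m$ that $H_m(BU;T)=0$ for all positive $T$. By Lemma~\ref{closure}, $\EM T\wedge E^{\wedge s}$ lies in $\N^+$. By the inductive hypothesis and the observation, all the spectra \eqref{cech} are $(m+2)$-connective. Hence $H_m(BU;T)\cong H_m(BQ;T)=0$.

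For (b), take $T=\Z$. This time $E\in\N^+$, so again $\EM T\wedge E^{\wedge s}\in\N^+$. Since $U$ is good, all the spectra \eqref{cech} are contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suspension} assuming Lemma \ref{vanishing}]
Let $\V$ have class at most $c$. Write $U_j=\Aut^k(\V_j)$ and $U'_j=\Aut^{k+1}(\V_j)$, and put
\[
W_j=U_j\times_{U'_j}U'_c\qquad(1\le j\le c).
\]
Since $U_1=U_1'=GL$, the homomorphism $\sigma$ factors as
\[
U_c=W_c\to W_{c-1}\to\dots\to W_1=U'_c .
\]
By Lemma~\ref{extension}, $W_j$ is obtained from $GL$ by successive extensions, with kernels $A^k_2,\dots,A^k_j$ and then $A^{k+1}_{j+1},\dots,A^{k+1}_c$. So every $W_j$ is good, by Lemmas \ref{vanishing}, \ref{closure}(c) and \ref{descent}(a). We will show that each map $BW_j\to BW_{j-1}$ is a homology isomorphism.

Let $Q=U_{j-1}\times_{U'_{j-1}}U'_j$. The map $W_{j-1}\to Q$ is surjective, and $W_j=U_j\times_QW_{j-1}$. Both $U_j$ and $Q$ are extensions of $U_{j-1}$, and the map $U_j\to Q$ restricts on the kernels to $\sigma:A^k_j\to A^{k+1}_j$. Using a mapping path object, factor this map of simplicial $GL$-modules as a weak equivalence followed by a fibration:
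\[
A^k_j\overset{i}{\longrightarrow}\widetilde A\longrightarrow A^{k+1}_j .
\]
The fibration is onto on $\pi_0$ by Lemma~\ref{fiber}, so it is surjective. Its kernel $K$ satisfies $\EM K\in\N^+$ by Lemma~\ref{closure}(c).

Push out the extension $U_j$ along $i$, by setting
\[
\widetilde U=(\widetilde A\rtimes U_j)\big/\{(-i(a),a):a\in A^k_j\}.
\]
Then $U_j\to\widetilde U$ is a weak equivalence, and $\widetilde U\to Q$ is surjective with kernel $K$. Pull back along the surjection $W_{j-1}\to Q$. We obtain a weak equivalence $W_j\to\widetilde W$ over $W_{j-1}$ and an extension
\[
1\to K\to\widetilde W\to W_{j-1}\to1 .
\]
The group $\widetilde W$ is good because $W_j$ is, so Lemma~\ref{descent}(b) completes the proof.
\end{proof}

\subsection{Proof of vanishing}\label{vanishingproof}

Only Lemma~\ref{vanishing} is left. For $a=0$ it is Betley's theorem \cite{Be}. In general it can be extracted from Scorichenko's theorem and Pirashvili's vanishing lemma, for which see \cite{FP}. We give a direct proof. It uses square-zero extensions, in the manner of stable $K$-theory, together with the following argument of Quillen \cite{Q2}.

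\begin{Lemma}\label{affine}
Let $S$ be a ring and $D$ a left $S$-module, and put $\Aff_n=D^n\rtimes GL_n(S)$. Then $\Aff_\infty\to GL(S)$ is an isomorphism on integral homology.
\end{Lemma}

\begin{proof}
The projection has a section. Let $\rho:\Aff_n\to\Aff_n$ be the projection followed by the section. We must show that $\rho$ induces the identity on $H_*(\Aff_\infty)$.

The matrix of $(x,y)\mapsto(x,y-x)$ conjugates $g\oplus g$ to $g\oplus\rho(g)$, for every $g\in\Aff_n$. Let $\iota$ be the map from $B\Aff_n$ to the group completion $Y$ of $\coprod_nB\Aff_n$. Then $\iota+\iota\simeq\iota+\iota\rho$, and so $\iota\simeq\iota\rho$. Since $H_*(\Aff_\infty)$ is the homology of a component of $Y$, the claim follows.
\end{proof}

\begin{Lemma}\label{additive}
Lemma \ref{vanishing} holds if $\T$ is additive in every variable.
\end{Lemma}

\begin{proof}
Fix $b>a$. In this proof, ``system'' means a coefficient system of type $(a,b)$ that is additive in every variable.

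Let $\Lambda=\bigcup_nR^n$ be the $GL$-module of column vectors, and let $\Lambda^\vee$ be that of row vectors. Put $T_0=\Lambda^{\otimes b}\otimes(\Lambda^\vee)^{\otimes a}$, with tensor products taken over $\Z$. Evaluation at $(R,\dots,R)$ identifies the multi-additive functors with the modules over a tensor product of copies of $R$ and $R^{op}$. The free module of rank one gives $T_0$. So every system $T$ fits in an exact sequence of systems
\[
0\to T_1\to\textstyle\bigoplus T_0\to T\to0 .
\]
Suppose the lemma is false. Let $m$ be the least degree in which some system has nonzero homology. The exact sequence shows that $H_m(GL;T_0)\ne0$.

Choose $s>m$. Let $J$ be the bimodule $R\otimes_\Z R$, so that $M_\infty(J)=\Lambda\otimes\Lambda^\vee$ as a $GL$-module. Consider the simplicial square-zero extension $S=R\ltimes K(J,s)^{a}$, and the simplicial module $D=K(R,s)^{b-a}$, on which $S$ acts through $R$. Define pointed $GL$-spaces
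\[
Y_1=\dots=Y_a=K(\Lambda\otimes\Lambda^\vee,s+1),\qquad Y_{a+1}=\dots=Y_b=K(\Lambda,s+1).
\]
Form the groups of Lemma~\ref{affine} degreewise. Then $B\Aff_\infty\to BGL(S)$ is the projection
\[
(Y_1\times\dots\times Y_b)_{hGL}\to(Y_1\times\dots\times Y_a)_{hGL},
\]
and by that lemma it is a homology isomorphism.

The suspension spectrum of a product splits naturally into those of the smash products of its factors. Since $b>a$, the summand given by $Z=Y_1\wedge\dots\wedge Y_b$ is killed by the projection. Hence the spectral sequence
\[
E^2_{u,v}=H_u(GL;\widetilde H_vZ)
\]
converges to zero.

Put $v_0=b(s+1)$. The groups $\widetilde H_vZ$ vanish for $v<v_0$, and $\widetilde H_{v_0}Z=T_0$. For $v\le v_0+s$ they agree with the homology of the smash product of the corresponding Eilenberg--MacLane spectra. That homology is additive in each of the $b$ coefficient groups, so in this range $\widetilde H_vZ$ is a system.

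No differential can hit $E^2_{m,v_0}=H_m(GL;T_0)$, which lies in the bottom row. The differentials leaving it land in subquotients of $H_{m-r}(GL;\widetilde H_{v_0+r-1}Z)$ with $2\le r\le m$. These groups vanish by the minimality of $m$. So $H_m(GL;T_0)$ survives, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{vanishing}]
Suppose that $\T$ has degree at most $r_t\ge1$ in its $t$-th covariant variable. We use induction on $\sum_t(r_t-1)$, for all positive types at once. If this number is zero, Lemma~\ref{additive} applies. Otherwise choose a variable with $r=r_t\ge2$, and suppress the other variables from the notation.

The cross effect $\Cr_r\T(P_1,\dots,P_r)$ is additive in $P_1,\dots,P_r$. It defines a coefficient system $T'$ of type $(a,b+r-1)$, and $H_*(GL;T')=0$ by induction. The symmetric group $\Sigma_r$ acts on the functor $\T'(P)=\Cr_r\T(P,\dots,P)$, and the fold map $P^{\oplus r}\to P$ induces a natural map
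\[
\mu:H_0(\Sigma_r;\T')\to\T .
\]

The $r$-th cross effect of $\T'$ is a sum of $r!$ copies of $\Cr_r\T$, permuted freely by $\Sigma_r$. Since $\Cr_r$ is exact, it follows that $\Cr_r\mu$ is an isomorphism and that $\Cr_rH_v(\Sigma_r;\T')=0$ for $v>0$. So the kernel of $\mu$, the cokernel of $\mu$, and the functors $H_v(\Sigma_r;\T')$ for $v>0$ have degree less than $r$ in $P$. They have type $(a,b)$, and their degrees in the other variables have not increased. By induction, $GL$ has no homology with coefficients in any of them.

Now $H_*(GL\times\Sigma_r;T')=0$, because $H_*(GL;T')=0$. In the spectral sequence
\[
H_u\big(GL;H_v(\Sigma_r;T')\big)\Longrightarrow H_{u+v}(GL\times\Sigma_r;T')
\]
all rows with $v>0$ vanish, so the row $v=0$ vanishes too. As $\mu$ induces an isomorphism on the homology of $GL$, we get $H_*(GL;T)=0$.
\end{proof}

Theorem~\ref{suspension}, and with it the Main Theorem, is now proved.

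\end{document}
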